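\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\si{\sigma}
\def\la{\lambda}
\def\phi{\varphi}
\def\R{\mathbb R}
\def\curlR{\mathcal R}
\def\curlC{\mathcal C}
\def\curlW{\mathcal W}
\newcommand{\B}[1]{{}^{#1}B}
\newcommand{\hB}[1]{{}^{#1}\hat B}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ricci}{Ricci}
\DeclareMathOperator{\Sc}{R}
\newcommand{\hRiem}{\widehat{\Riem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title[Ricci flow of regions without completeness]
{Ricci flow of regions with curvature bounded below, without completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

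\begin{abstract}
We study smooth solutions to Ricci flow in dimension $n\geq3$ which may be
incomplete and may have unbounded curvature. The only assumption at positive
times is that the unit ball about one point has compact closure. If at time zero
this ball has volume bounded below, and Ricci curvature ($n=3$) or
$\mathrm{PIC}_1$ curvature ($n\geq4$) bounded below, then smaller balls are
smoothed out for a definite time and retain such bounds. Moreover, the initial
ball determines the solution on them up to an error $e^{-1/(N^2t)}$. The main
step is a proof that Perelman's Pseudolocality Theorem holds, in every dimension,
under the same local assumption.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, a \emph{solution} $(M^n,g(t))_{t\in[0,T]}$ is a solution to
R.~Hamilton's Ricci flow \cite{HaThree},
$$\frac{\partial}{\partial t}g=-2\Ricci(g),$$
which is smooth on $M\times[0,T]$, where $M$ is connected and has no boundary.
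Neither completeness nor a curvature bound is assumed. We call a solution
\emph{$r$-complete at $p$} if, for each $t\in[0,T]$, the $g(t)$-ball $\B{t}_r(p)$
has compact closure in $M$. This condition is qualitative, and it puts no
restriction on the solution away from these balls.

M.~Simon \cite{Sim} showed that a non-collapsed three dimensional ball with
sectional curvature bounded below is smoothed out by the flow for a definite
time, and that the lower bounds persist. M.~Simon and P.~Topping \cite{ST1}
replaced sectional curvature by Ricci curvature. Both theorems are about
complete solutions with bounded curvature, because both rely on G.~Perelman's
Pseudolocality Theorem (Section 10 of \cite{Per}, see also \cite{CTY}). As
Section 2 of \cite{Sim} points out, these two global assumptions keep the result
from being truly local. Recently S.~Huang and Z.~Peng \cite{HP1,HP2} proved
pseudolocality for all \emph{complete} solutions, which disposes of the curvature
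bound. Here we remove completeness as well. We also treat all dimensions, and we
add a conclusion which compares different solutions.

\begin{notation}
$\curlR$ is the curvature operator, $\mathrm I$ is the curvature operator of the
unit sphere, $\Sc$ is the scalar curvature, $d_t$ is the distance at time $t$,
and $\Box=\partial_t-\Delta$. We regard $\Riem$ as a $(1,3)$ tensor. $\curlC$ is
any one of the following cones of curvature operators: non-negative,
$2$-non-negative, weakly $\mathrm{PIC}_2$, weakly $\mathrm{PIC}_1$. Each is
convex, contains the first, and forces $\Ricci\geq0$. For $n=3$ the first two
mean $\sec\geq0$ and $\Ricci\geq0$. Following \cite{Per,WaA}, we put
$$\curlW(g,\phi,\tau)=\int\big(4\tau|\nabla\phi|^2+\tau\Sc\phi^2-\phi^2\log\phi^2\big)
-\frac n2\log(4\pi\tau)-n,$$
and $\mu(\Omega,g,\tau)$ is the infimum of $\curlW$ over all
$\phi\in C_c^\infty(\Omega)$ with $\int\phi^2=1$. Objects belonging to a second
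solution $\hat g$ carry a hat.
\end{notation}

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq3$, $r,v_0,k>0$ and $0<\al<1$. Let $(M^n,g(t))_{t\in[0,T]}$ be a
solution which is $r$-complete at $p$, and suppose that
\begin{itemize}
\item $\vol(\B0_r(p))\geq v_0r^n$, and
\item $\curlR(g(0))+kr^{-2}\,\mathrm I\in\curlC$ on $\B0_r(p)$.
\end{itemize}
There are $N=N(n,v_0,k,\al)$ and $\tilde v_0=\tilde v_0(n,v_0,k)>0$ such that, for
$0<t\leq\min(T,r^2/N^2)$, the set $G_t=\B{t}_{r(1-\al)}(p)\cup\B0_{r(1-\al)}(p)$
lies in $\B0_r(p)$ and
\begin{itemize}
\item[(a)] $\vol(\B{t}_r(p))\geq\tilde v_0r^n$,
\item[(b)] $\curlR(g(t))+N^2r^{-2}\,\mathrm I\in\curlC$ on $G_t$,
\item[(c)] $|\Riem(g(t))|\leq N^2/t$ on $G_t$.
\item[(d)] Let $(M',g'(t))_{t\in[0,T]}$ be any solution which is $r$-complete at
$p'$, and whose initial $r$-ball about $p'$ is identified with $\B0_r(p)$ by a
Riemannian isometry taking $p'$ to $p$. Then, on $G_t$,
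$$|g(t)-g'(t)|+t\,|\Riem(g(t))-\Riem(g'(t))|\leq\exp\Big(-\frac{r^2}{N^2t}\Big).$$
\end{itemize}
\end{theorem}

\begin{remark}
For $n=3$ and complete solutions with bounded curvature, (a)--(c) are the main
theorems of \cite{Sim} and \cite{ST1}. The \emph{existence} of some local
solution with such estimates is due to R.~Hochard \cite{Ho} and Simon--Topping
\cite{ST2} for $n=3$, and to Bamler--Cabezas-Rivas--Wilking \cite{BCW} and Y.~Lai
\cite{Lai} in higher dimensions. Theorem \ref{main} is about \emph{every}
$r$-complete solution.
\end{remark}

\begin{remark}
It is not enough for the ball to have compact closure at time zero. There are
incomplete solutions which start from a Euclidean ball and lose almost all their
volume in an arbitrarily short time: see Section 2 of \cite{ST1}. In fact our
hypothesis is necessary, up to the constants. If $\B0_r(p)$ has compact closure
and (c) holds, then $\B{t}_{r(1-\al)-\be N\sqrt t}(p)$ has compact closure, by
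Lemma \ref{shrink} below.
\end{remark}

Theorem \ref{main} will be deduced from the next theorem, which involves no sign
condition on the curvature. It says that if an initial ball admits one good
solution, then every $r$-complete solution follows that one.

\begin{theorem}\label{compare}
For $n\geq2$, $c\geq1$ and $0<\al<1$ there is a $K=K(n,c,\al)$ with the following
property. Let $(M^n,g(t))_{t\in[0,T]}$ be a solution which is $r$-complete at
$p$. Let $U=\B0_r(p)$, and let $(U,\hat g(t))_{t\in[0,T]}$ be a solution with
$\hat g(0)=g(0)$ such that, for $t\in(0,T]$,
\begin{itemize}
\item $|\hRiem|\leq c/t$ on $U$, and
\item $\vol_{\hat g(t)}(\hB{t}_{\sqrt t}(x))\geq t^{n/2}/c$ whenever this ball has
compact closure in $U$.
\end{itemize}
Then, for $0<t\leq\min(T,r^2/K^2)$,
$$|g-\hat g|_{\hat g}+t\,|\Riem-\hRiem|_{\hat g}\leq\exp\Big(-\frac{r^2}{K^2t}\Big)
\quad\text{on }\hB{t}_{r(1-\al)}(p).$$
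\end{theorem}

This in turn rests on a local form of the Pseudolocality Theorem.

\begin{theorem}\label{pseudo}
For $n\geq2$ and $0<a\leq1$ there is a $\de=\de(n,a)\in(0,1)$ with the following
property. Let $(M^n,g(t))_{t\in[0,T]}$ be a solution which is $r$-complete at
$p$, and suppose that $\mu(\B0_r(p),g(0),\tau)\geq-\de$ for all
$0<\tau\leq r^2$. Then
$$|\Riem|\leq a/t\quad\text{on }\B{t}_{r/4}(p),\qquad 0<t\leq\min(T,\de r^2).$$
\end{theorem}

\begin{remark}
The formulation in terms of $\mu$ is that of B.~Wang \cite{WaB}, which was
extended to all complete solutions in \cite{HP2}. By \eqref{iso} below,
Perelman's scalar curvature and isoperimetric hypotheses imply this one on a
smaller ball. For surfaces, B.-L.~Chen proved pseudolocality for $r$-complete
solutions starting from a ball of bounded geometry (Proposition 3.9 of
\cite{Chen}). His proof uses that the scalar curvature is the whole curvature.
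L.~Cheng \cite{Cheng} considers incomplete manifolds of any dimension, but
constructs one particular solution with the estimate.
\end{remark}

\section{Comments on the proofs, and on the role of completeness}
The usual proofs of pseudolocality solve the conjugate heat equation on all of
$M$, and use a Harnack inequality $H\leq\text{const}$ for the solution $u$. Here
$H$ is Perelman's quantity \eqref{Hdef}. In \cite{WaA,HP2} the final value of $u$
comes from a minimiser of the entropy, and $\sqrt u$ is cut off at time zero to
give a test function. We keep this outline. The Harnack inequality is where
completeness is needed. Dirichlet conditions on a ball do not help, since $H$
then tends to $+\infty$ at the boundary.

Instead we add to the equation an absorbing potential $V$, comparable to
$(\eta+\ep)^{-2}$, where $\eta$ is Perelman's distance cut-off function. This has
three effects.
\begin{itemize}
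\item[(i)] As $\ep\to0$, the mass of $u$ outside the ball tends to zero. So we may
replace the outside by any closed manifold with any smooth family of metrics.
\item[(ii)] The evolution of $H$ acquires a term $\Delta V$, which we cannot
estimate. So we give up the pointwise inequality and study $\int\Psi(H)u$ for a
convex function $\Psi$. After an integration by parts, only
$\iint(|\nabla V|^2+V)u$ remains.
\item[(iii)] This integral is small, uniformly in $\ep$. To see this one needs
only an \emph{upper} bound for $\Box\eta$, which follows from a curvature bound
near the centre of the ball.
\end{itemize}
The outcome is Theorem \ref{entropy}, an almost monotonicity formula for the local
entropy of $r$-complete solutions. Theorem \ref{pseudo} follows from it by
Perelman's point picking argument, much as in \cite{WaB,HP2}. No result of
\cite{HP1,HP2} is used.

Theorem \ref{compare} is proved by induction over geometrically growing time
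intervals, a scheme taken from \cite{Ho,ST2}. As in \cite{Sim}, pseudolocality
carries the estimates across a short interval, with worse constants. We then
recover the constants with a quantitative local version of B.~Kotschwar's energy
argument \cite{Ko}. Uniqueness of complete solutions with curvature at most $c/t$
is due to M.-C.~Lee \cite{Lee2}, whose proof includes a related local stability
estimate in DeTurck's gauge; see also \cite{Lee1}.

\section{Some local lemmata}
We start with known facts about distances.

\begin{lemma}\label{distance}
Let $(M^n,g(t))_{t\in[0,T]}$ be a solution which is $r$-complete at $p$.
\begin{itemize}
\item[(i)] $\min(d_t(p,x),r)$ is continuous in $(x,t)$, and locally Lipschitz where
it is less than $r$. For $s<r$ the set $\{(x,t):d_t(p,x)\leq s\}$ is compact.
\item[(ii)] If $\Ricci\leq(n-1)/t$ on $\B{t}_{\sqrt t}(p)$ for all $t\in(0,T]$, then
$\Box\big(d_t(p,\cdot)+4n\sqrt t\big)\geq0$ in the sense of distributions on
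$\{\sqrt t<d_t(p,\cdot)<r\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $t_0$ and $s'<r$. On the compact set $\{d_{t_0}(p,\cdot)\leq s'\}$, lengths at
times $t$ and $t'$ differ by a factor of at most $e^{C|t-t'|}$, for some $C$. A
curve from $p$ which leaves this set therefore has $g(t)$-length at least
$s'e^{-C|t-t_0|}$. These two facts give (i). Part (ii) is Lemma 8.3(a) of
\cite{Per} with $K=1/t$ and $r_0=\sqrt t$. Its proof takes place along minimising
geodesics from $p$, and these exist in $\B{t}_r(p)$. As usual, the cut locus
contributes a non-positive measure to $\Delta d_t$.
\end{proof}

\begin{lemma}[Lemma 3.2 and Corollary 3.3 of \cite{ST1}]\label{shrink}
There is a $\be=\be(n)\geq1$ such that the following holds for any solution.
Suppose that $\B0_r(p)$ has compact closure, and that $|\Riem|\leq F(t)^2$ on
$\B0_r(p)\cap\B{t}_r(p)$ for $t\in(0,T]$, where $F\geq0$ is continuous and
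integrable. Then the $g(t)$-balls about $p$ of radius $r-\frac\be2\int_0^tF$ form
a non-increasing family of sets. In particular, if $F^2=c/t$, then
$\rho(x,t)=d_t(p,x)+\be\sqrt{ct}$ satisfies
\begin{equation}\label{mono}
\rho(x,t')\leq\rho(x,t)\quad\text{whenever }t'\leq t\text{ and }\rho(x,t)<r.
\end{equation}
\end{lemma}

The next lemma, also well known, will let us check the hypothesis of Theorem
\ref{pseudo}.

\begin{lemma}\label{small}
For $n\geq2$, $\ell\geq1$ and $\de>0$ there is an
$s_0=s_0(n,\ell,\de)\in(0,\frac12]$ such that the following holds. If
$B_1(x)\subseteq(M^n,g)$ has compact closure, $|\Riem|\leq\ell$ on $B_1(x)$ and
$\vol(B_1(x))\geq1/\ell$, then $\mu(B_{s_0}(x),g,\tau)\geq-\de$ for
$0<\tau\leq s_0^2$.
\end{lemma}
\begin{proof}
Suppose that every smooth domain compactly contained in an open set $\Omega$ has
perimeter at least $\la$ times that of the Euclidean ball of the same volume. The
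Schwarz symmetrisation $\phi^*$ of $|\phi|$ then satisfies
$\int|\nabla\phi|^2\geq\la^2\int|\nabla\phi^*|^2$. The Euclidean logarithmic Sobolev
inequality at scale $\la^2\tau$ gives
\begin{equation}\label{iso}
\mu(\Omega,g,\tau)\geq n\log\la+\tau\inf_\Omega\Sc .
\end{equation}
By \cite{CGT}, the injectivity radius at $x$ is bounded below in terms of $n$ and
$\ell$. By the Rauch comparison theorem, we may therefore take $\la\to1$ for
$\Omega=B_s(x)$ as $s\to0$, at a rate depending only on $n$ and $\ell$.
\end{proof}

For two solutions $g,\hat g$ on the same manifold, with Christoffel symbols
$\Gamma,\hat\Gamma$, we define the scale invariant quantities
$$\Theta_0=|g-\hat g|_{\hat g}+\sqrt t\,|\Gamma-\hat\Gamma|_{\hat g},\qquad
\Theta=\Theta_0+t\,|\Riem-\hRiem|_{\hat g}.$$
Our last lemma turns rough closeness on a large ball into strong closeness at its
centre.

\begin{lemma}\label{energy}
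For $n\geq2$ and $c\geq1$ there is an $L_0=L_0(n,c)\geq1$ such that the following
holds. Let $g,\hat g$ be solutions on $U^n\times[0,t_0]$ with $g(0)=\hat g(0)$, and
let $\hat g$ be $s$-complete at $x$, where $s\geq L_0\sqrt{t_0}$. Suppose that for
all $t\in(0,t_0]$ we have $\vol_{\hat g(t)}(\hB{t}_{\sqrt t}(x))\geq t^{n/2}/c$, and
\begin{equation}\label{rough}
\Theta_0\leq\tfrac12,\qquad|\Riem|_g\leq c/t,\qquad|\hRiem|_{\hat g}\leq c/t
\end{equation}
on $\hB{t}_s(x)$. Then $\Theta(x,t_0)\leq\exp(-s^2/(L_0^2t_0))$.
\end{lemma}
\begin{proof}
Scale so that $t_0=1$. The letters $C$ and $\kappa$ denote large and small positive
constants which depend only on $n,c$ and may change from line to line. We take $s$
large in terms of them. Norms, derivatives and integrals refer to $g$; note that
$\frac12\hat g\leq g\leq2\hat g$. Let $\rho=\hat d_t(x,\cdot)+\be\sqrt{ct}$.

If $y\in\hB{t}_{s/2}(x)$, then \eqref{mono} shows that \eqref{rough} holds on
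$\hB{t}_{\sqrt t}(y)\times[t/2,t]$. The local estimates of W.-X.~Shi \cite{Shi} give
\begin{equation}\label{shi}
|\nabla^j\Riem|+|\hat\nabla^j\hRiem|\leq Ct^{-1-j/2}
\quad\text{on }\hB{t}_{s/2}(x),\quad j=1,2.
\end{equation}
Put $h=g-\hat g$, $A=\Gamma-\hat\Gamma$ and $S=\Riem-\hRiem$. The flow equation
determines all time derivatives at $t=0$ from $g(0)$. Hence $h,A,S$ are $O(t^j)$ as
$t\to0$ for every $j$, uniformly on compact sets. Their evolution equations are
computed in \cite{Ko}. Inserting \eqref{rough} and \eqref{shi}, we get on
$\hB{t}_{s/2}(x)$
\begin{gather*}
|\partial_th|\leq C|S|,\qquad
|\partial_tA|\leq C\big(t^{-3/2}|h|+t^{-1}|A|+|\nabla S|\big),\\
|\partial_tS-\Delta S-\operatorname{div}Y|\leq
C\big(t^{-2}|h|+t^{-3/2}|A|+t^{-1}|S|\big),
\end{gather*}
where $Y^i=g^{ij}\nabla_j\hRiem-\hat g^{ij}\hat\nabla_j\hRiem$ satisfies
$|Y|\leq C(t^{-3/2}|h|+t^{-1}|A|)$.

Let $J=t^{-2}|h|^2+t^{-1}|A|^2+|S|^2$. Then $J\leq Ct^{-2}$, $|Y|^2\leq CJ/t$ and
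$$\partial_tJ\leq\frac CtJ+\frac12|\nabla S|^2
+2\langle S,\Delta S+\operatorname{div}Y\rangle.$$
Let $\omega$ be a locally Lipschitz weight supported in $\{\rho\leq s/2\}$, and let
$E(t)=\int J\omega^2$. Integration by parts and Young's inequality give, for almost
every $t$ and some $C_1=C_1(n,c)$,
\begin{equation}\label{Eprime}
E'\leq\frac{C_1}tE+\int J\big(\partial_t\omega^2+C_1|\nabla\omega|^2\big).
\end{equation}

We now choose $\omega$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on
$(-\infty,\frac34]$ and $\chi=1$ on $[\frac78,\infty)$. Set
$$b=\frac s4t^{1/4},\quad m=\frac{b^2}{32C_1t},\quad z=\frac{s/2-\rho}b,\quad
\xi=-m(1-z)_+,\quad\omega=\chi(z)e^\xi .$$
Where $z\geq0$, we have $|\nabla z|^2\leq2b^{-2}$, and $\partial_tz\leq-z/(4t)$ by
\eqref{mono}. Also $m'=-m/(2t)$. So where $\frac34\leq z<1$,
$$\partial_t\xi\leq\frac m{4t}(2-3z)\leq-\frac m{16t},\qquad
C_1|\nabla\xi|^2\leq\frac{2C_1m^2}{b^2}=\frac m{16t}.$$
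Where $z\geq1$ we have $\xi=0$. It follows that, almost everywhere,
$$\partial_t\omega^2+C_1|\nabla\omega|^2\leq2C_1e^{2\xi}\chi'(z)^2|\nabla z|^2
\leq Cb^{-2}e^{-m/4}.$$
Here $m$ is a fixed multiple of $s^2/\sqrt t$, while
$\vol(\hB{t}_{s/2}(x))\leq Ce^{Cs/\sqrt t}$ by volume comparison. For large $s$,
\eqref{Eprime} therefore yields $E'\leq C_1E/t+e^{-\kappa s^2/\sqrt t}$. Since
$t^{-C_1}E(t)\to0$ as $t\to0$, we get
$E(1)\leq\int_0^1t^{-C_1}e^{-\kappa s^2/\sqrt t}dt$. As $\omega(\cdot,1)=1$ on
$\hB1_1(x)$, we conclude that at time one
\begin{equation}\label{L2}
\int_{\hB1_1(x)}\big(|h|^2+|A|^2+|S|^2\big)\leq e^{-\kappa s^2}.
\end{equation}

It remains to make this pointwise. Let
$D=\nabla\Riem-\hat\nabla\hRiem=\nabla S+A*\hRiem$. By \eqref{rough} and
\eqref{shi}, the tensors $h,S,D$ and their first covariant derivatives are bounded
by $C$ on $\hB1_1(x)$ at time one. Let $\zeta$ be a cut-off function on this ball
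which equals one on $\hB1_{1/2}(x)$ and has $|\nabla\zeta|\leq C$. Integrating by
parts and using \eqref{L2},
$$\int\zeta^2|D|^2=\int\zeta^2\langle D,\nabla S+A*\hRiem\rangle
\leq C\int_{\hB1_1(x)}(|S|+|A|)\leq e^{-\kappa s^2}.$$
By the Bishop--Gromov theorem, balls about $x$ of radius $s'\leq1$ have volume at
least $(s')^n/C$. Hence each $F\in\{|h|,|S|,|D|\}$, being bounded and Lipschitz with
constant $C$, satisfies $F(x)^{n+2}\leq C\int_{\hB1_{1/2}(x)}F^2$. Thus
$|h|+|S|+|D|\leq e^{-\kappa s^2}$ at $(x,1)$.

Our hypotheses also hold on $[0,t]$ for each $t\leq1$. So, by scaling,
$$|h|+t|S|+t^{3/2}|D|\leq e^{-\kappa s^2/t}\quad\text{at }(x,t).$$
Finally, $\partial_t\Gamma=g^{-1}*\nabla\Ricci$ gives
$\partial_t|A|\leq C(t^{-1}|A|+|D|+t^{-3/2}|h|)$ at $x$. Integrating this as we did
for $E$ gives $|A|(x,1)\leq e^{-\kappa s^2}$. The lemma follows for $L_0$ large.
\end{proof}

\section{Proof of Theorem \ref{pseudo}}
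Most of the work goes into the following estimate. For complete solutions,
estimates of this type are proved in \cite{WaA} (with bounded curvature) and in
\cite{HP2}.

\begin{theorem}\label{entropy}
There are $\si_0=\si_0(n)>0$ and an absolute constant $C_0$ with the following
property. Let $(M^n,g(t))_{t\in[0,T]}$ be a solution which is $1$-complete at $p$,
with $\Ricci\leq(n-1)/t$ on $\B{t}_{\sqrt t}(p)$ for all $t\in(0,T]$. If $\tau_0>0$
and $\si:=T+\tau_0\leq\si_0$, then
$$\mu\big(\B{T}_{1/2}(p),g(T),\tau_0\big)\geq\mu\big(\B0_1(p),g(0),\si\big)-C_0\si .$$
\end{theorem}
\begin{proof}
Fix $\phi_0\in C_c^\infty(\B{T}_{1/2}(p))$ with $\int\phi_0^2=1$ at time $T$, and put
$\la=\curlW(g(T),\phi_0,\tau_0)$. We have to show that
$\mu(\B0_1(p),g(0),\si)\leq\la+C_0\si$.

Take $\si_0\leq(40n)^{-2}$. Fix a smooth non-increasing function $\eta_0$ which is
$1$ on $(-\infty,\frac58]$ and $0$ on $[\frac34,\infty)$, and let
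$\eta=\eta_0(d_t(p,\cdot)+4n\sqrt t)$. Then $\eta=1$ on $\B{t}_{1/2}(p)$ and $\eta=0$
off $\B{t}_{3/4}(p)$. By Lemma \ref{distance} there is an absolute constant
$\Lambda\geq1$ with
\begin{equation}\label{eta}
|\nabla\eta|^2\leq\Lambda,\qquad\Box\eta\leq\Lambda,
\end{equation}
the latter in the sense of distributions.

By Lemma \ref{distance}(i), some open set $\Omega$ with compact closure in $M$
contains all the balls $\B{t}_{7/8}(p)$. Let $X$ be the double of a compact connected
smooth domain whose interior contains $\overline\Omega$, or $X=M$ if $M$ is closed.
Using a partition of unity, extend $g(t)|_\Omega$ to a smooth family of metrics on
the closed manifold $X$. We still call it $g(t)$, although it need not solve the
Ricci flow outside $\Omega$. Extend $\eta$ by zero. Balls continue to mean the
original subsets of $\Omega$, and integrals are over $X$ unless we say otherwise.
For $\ep\in(0,\frac12)$ put
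$$q=\ep+(1-\ep)\eta\in[\ep,1],\qquad\Phi=q^{-4}-1\geq0,\qquad
\tau=\si-t\in[\tau_0,\si].$$
Below, $C$ denotes absolute constants. $C_*$ denotes constants which may depend on
$(X,g(t))$, on $\la$ and on $\tau_0$, but \emph{not on $\ep$}. For a positive function
$u=(4\pi\tau)^{-n/2}e^{-f}$ we write
\begin{equation}\label{Hdef}
H=\tau\big(2\Delta f-|\nabla f|^2+\Sc\big)+f-n,\qquad
P=\Ricci+\nabla^2f-\frac g{2\tau}.
\end{equation}
The argument has four steps.

\medskip\noindent
{\bf Step 1.} \emph{There is a smooth positive function $u_T$ on $X$ such that, at
time $T$, we have $\int u_T=1$, $H\leq\la$ and $\int\Phi u_T\leq\si$.}

Let $\psi\geq0$ be smooth, zero on the support of $\phi_0$, and equal to one off
$\B{T}_{1/2}(p)$. For $j>0$, minimise $\curlW(g(T),w,\tau_0)+j\int\psi w^2$ subject to
$\int w^2=1$. On a closed connected manifold, this logarithmic Sobolev functional
with a smooth potential is bounded below and has a smooth positive minimiser $w$
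\cite{Ro}. Comparison with $\phi_0$ shows that the minimum $\la_j$ is at most $\la$.
For $u_T=w^2$, the Euler--Lagrange equation reads $H+j\psi=\la_j$. So $H\leq\la$.
Moreover
$$j\int\psi u_T\leq\la-\mu(X,g(T),\tau_0)\quad\text{and}\quad
\Phi(\cdot,T)\leq\ep^{-4}\psi .$$
Hence $\int\Phi u_T\leq\si$ once $j$ is large, depending on $\ep$. Only the three
stated properties of $u_T$ will be used.

\medskip\noindent
{\bf Step 2.} \emph{We evolve $u_T$ backwards with absorption, and show that little
mass reaches the region where $q$ is small.}

By mollifying $\frac{53}2\Lambda q^{-2}$ we obtain a smooth function $V$ on
$X\times[0,T]$ with
\begin{equation}\label{V}
26\Lambda q^{-2}\leq V\leq27\Lambda q^{-2},\qquad|\nabla V|\leq Cq^{-3}.
\end{equation}
Let $\bar{\Sc}=-\frac12\operatorname{tr}_g\partial_tg$, which equals $\Sc$ on
$\Omega$. Let $u$ be the smooth positive solution on $X\times[0,T]$ of
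$$\partial_\tau u=\Delta u-\bar{\Sc}u-Vu,\qquad u(\cdot,T)=u_T .$$
For a test function $F$ we have
\begin{equation}\label{dual}
\frac d{dt}\int Fu=\int(\Box F+VF)u .
\end{equation}
The choice $F=1$ shows that $\int u\leq1$ at all times. From \eqref{eta},
$$\Box\Phi=-4q^{-5}\Box q-20q^{-6}|\nabla q|^2\geq-24\Lambda q^{-6}.$$
Since $26y-y^3\leq52$ for $y\geq0$, it follows that
$$\Box\Phi+V\Phi\geq\Lambda(2q^{-6}-26q^{-2})\geq\Lambda(q^{-6}-52)$$
in the sense of distributions. As $u$ is smooth and positive, we may use this in
\eqref{dual} and integrate in time. With Step 1 we get
\begin{equation}\label{tail}
\int\Phi u\,\Big|_{t=0}+\Lambda\int_0^T\!\!\int q^{-6}u\leq\si+52\Lambda T\leq C\si .
\end{equation}
In particular, for $\si_0$ small,
\begin{equation}\label{mass}
\int u\,\Big|_{t=0}=1-\int_0^T\!\!\int Vu\geq1-C\si\geq\frac34 .
\end{equation}

\medskip\noindent
{\bf Step 3.} \emph{At time zero, $\int(H-\la-\si)_+\,u\leq C\si+C_*\ep^3$.}

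Let $Z=\partial_\tau g-2\Ricci$. This smooth tensor vanishes on $\Omega$ and does
not depend on $\ep$. We have
$$\partial_\tau g=2\Ricci+Z,\qquad
\partial_\tau f=\Big(\Delta f-|\nabla f|^2+\Sc-\frac n{2\tau}\Big)
+V+\tfrac12\operatorname{tr}Z .$$
When $Z$ and $V$ are absent, Perelman's pointwise computation (Proposition 9.1 of
\cite{Per}) gives $(\partial_\tau-\Delta)H+2\langle\nabla f,\nabla H\rangle=-2\tau|P|^2$.
In general we must add the linearisation of \eqref{Hdef} with respect to $(g,f)$ in
the directions $(0,V)$ and $(Z,\frac12\operatorname{tr}Z)$. So
\begin{equation}\label{Hevol}
(\partial_\tau-\Delta)H+2\langle\nabla f,\nabla H\rangle
=-2\tau|P|^2+2\tau\big(\Delta V-\langle\nabla f,\nabla V\rangle\big)+V+\mathcal E .
\end{equation}
The term $\mathcal E$, which comes from the second direction, vanishes on $\Omega$
and satisfies $|\mathcal E|\leq C_*(1+|\nabla f|^2+|\nabla^2f|)$.

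We need to estimate $\mathcal E$ only where $H>\la$. Everywhere
$|\nabla^2f|\leq|P|+C_*$. Where $H>\la$, the definition of $H$ gives
$$|\nabla f|^2\leq2\Delta f+\Sc+\frac{f-n-\la}\tau\leq C_*(1+|P|+f_+).$$
Hence $\mathcal E-2\tau|P|^2\leq C_*(1+f_+)$ there. Since $f_+u\leq C_*\sqrt u$, we
obtain
\begin{equation}\label{outside}
(\mathcal E-2\tau|P|^2)u\leq C_*(u+\sqrt u)\,\mathbf 1_{X\setminus\Omega}
\quad\text{where }H>\la .
\end{equation}

Choose a smooth function $\Psi$ with $\Psi=0$ on $(-\infty,\la]$, $\Psi'=1$ on
$[\la+\si,\infty)$ and $0\leq\Psi''\leq2/\si$. Then $0\leq\Psi'\leq1$ and
$\Psi(y)\geq(y-\la-\si)_+$. For any smooth $F$,
$$\int\Psi'(H)\big(\Delta F-\langle\nabla f,\nabla F\rangle\big)u
=-\int\Psi''(H)\langle\nabla H,\nabla F\rangle u .$$
We use this with $F=H$ and $F=V$, together with \eqref{Hevol} and \eqref{outside}:
\begin{align*}
\frac d{d\tau}\int\Psi(H)u
&=\int\Big[\Psi'\big(\partial_\tau H+\langle\nabla f,\nabla H\rangle\big)-V\Psi\Big]u\\
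&=\int\Big[-\Psi''\big(|\nabla H|^2+2\tau\langle\nabla H,\nabla V\rangle\big)
+(\Psi'-\Psi)V+\Psi'\big(\mathcal E-2\tau|P|^2\big)\Big]u\\
&\leq\int\big(\tau^2\Psi''|\nabla V|^2+V\big)u+C_*\int_{X\setminus\Omega}(u+\sqrt u).
\end{align*}
By \eqref{V}, the first term is at most $C\int q^{-6}u$, so its time integral is at
most $C\si$ by \eqref{tail}. On $X\setminus\Omega$ we have $q=\ep$, so \eqref{tail}
gives $\int_0^T\!\int_{X\setminus\Omega}u\leq C\ep^6$. By the Cauchy--Schwarz
inequality, the time integral of the second term is at most $C_*\ep^3$. Since
$\Psi(H)=0$ at time $T$, the claim of Step 3 follows.

\medskip\noindent
{\bf Step 4.} \emph{We cut off at time zero and let $\ep\to0$.}

Fix $\zeta\in C_c^\infty(\B0_{7/8}(p))$, independent of $\ep$, with $0\leq\zeta\leq1$
and $\zeta=1$ on $\B0_{3/4}(p)$. Let $m=\int\zeta^2u$ and $\phi=\zeta\sqrt{u/m}$. An
integration by parts gives
\begin{equation}\label{cut}
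\curlW(g,\phi,\tau)=\frac1m\int\big(\zeta^2H+4\tau|\nabla\zeta|^2
-\zeta^2\log\zeta^2\big)u+\log m .
\end{equation}
We use this at $t=0$, where $\tau=\si$. Off $\B0_{3/4}(p)$ we have
$\Phi=\ep^{-4}-1$, so by \eqref{tail} the mass of $u$ there is at most $C\ep^4$. By
\eqref{mass}, $\frac12\leq m\leq1$ for small $\ep$. Step 3 now gives
$$\mu(\B0_1(p),g(0),\si)\leq\curlW(g(0),\phi,\si)\leq\la+\si+C\si+C_*\ep^3 .$$
Letting $\ep\to0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pseudo}]
We may assume that $r=1$, $a\leq\frac12$ and $T\leq\de<\frac1{64}$. It is enough to
prove the theorem under the extra assumption
\begin{equation}\label{extra}
|\Riem|\leq1/t\quad\text{on }\B{t}_{\sqrt t}(p)\text{ for all }t\in(0,T].
\end{equation}
Indeed, by Lemma \ref{distance}(i), \eqref{extra} holds on a maximal interval
$(0,T']$ with $T'>0$. The conclusion at time $T'$ gives $|\Riem|\leq1/(2T')$ on
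$\B{T'}_{1/4}(p)$, and so $T'=T$ by continuity.

Suppose then that there are counterexamples satisfying \eqref{extra} for a sequence
$\de\to0$. We suppress the index. Theorem \ref{entropy}, applied on $[0,t]$, gives
\begin{equation}\label{later}
\mu(\B{t}_{1/2}(p),g(t),\tau)\geq-(1+2C_0)\de\quad\text{for }t\in(0,T],\ 0<\tau\leq\de .
\end{equation}

Call $(x,t)$ \emph{bad} if $|\Riem|(x,t)>a/t$, and let $L=\de^{-1/4}$. Start with a
bad point $(x,t)$ with $d_t(p,x)<\frac14$, and write $Q=|\Riem|(x,t)>a/\de$. If there
is a bad point $(x',t')$ with
$$t'\leq t,\qquad d_{t'}(p,x')\leq d_t(p,x)+LQ^{-1/2},\qquad|\Riem|(x',t')>4Q,$$
move to it and repeat. The numbers $LQ^{-1/2}$ sum to at most $2L\sqrt{\de/a}$, which
tends to zero. So we stay in the compact set $\{d_t(p,\cdot)\leq\frac13\}$, and the
process stops at a bad point $(\bar x,\bar t)$. Write $Q$ for its curvature, and put
$s=d_{\bar t}(p,\bar x)+LQ^{-1/2}\leq\frac13$.

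For $t\in[\bar t-a/(2Q),\bar t]$ we have $t\geq\bar t/2$, so $a/t\leq2Q$. Therefore
$|\Riem|\leq4Q$ on all of $\B{t}_s(p)$ for these $t$. Lemma \ref{shrink}, started at
time $t$ with $F=2\sqrt Q$, shows that
$$\B{\bar t}_{(L-\be)Q^{-1/2}}(\bar x)\subseteq\B{t}_s(p)\subseteq\B{t}_{1/2}(p).$$

Scale by $Q$ and move $\bar t$ to zero. On a relatively compact ball of radius
$L-\be\to\infty$ about $\bar x$, and for times in $[-a/2,0]$, we now have
$|\Riem|\leq4$. The bound \eqref{later} holds on this ball for $\tau\leq a$, since
$Q\de>a$. These two facts bound the volume of the unit ball about $\bar x$ from below
(Section 4 of \cite{Per}). By \cite{CGT} and Hamilton's compactness theorem
\cite{HaComp}, a subsequence converges to a complete solution
$(M_\infty,g_\infty(t))_{t\in(-a/2,0]}$ with bounded curvature, and with $|\Riem|=1$
at the base point at time zero. Compactly supported test functions can be
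transplanted to the sequence, so $\mu(M_\infty,g_\infty(t),\tau)\geq0$ for all
$\tau\leq a$. By Lemma \ref{rigid} of the Appendix, $g_\infty(0)$ is flat. This is a
contradiction.
\end{proof}

\section{Proof of Theorem \ref{compare}}
Scale so that $r=1$. Put $\theta=\al/100$, $\rho(x,t)=\hat d_t(p,x)+\be\sqrt{ct}$, and
$$Z(R,t_1)=\{(x,t)\in U\times[0,t_1]:\rho(x,t)\leq R\},\qquad R<1 .$$
Lemma \ref{shrink} applies to $\hat g$ with any radius less than one. So if
$(x,t)\in Z(R,t_1)$, then $\{x\}\times[0,t]\subseteq Z(R,t_1)$. Each time slice of
$Z(R,t_1)$ lies in the compact set $\{d_0(p,\cdot)\leq R\}\subseteq U$, and contains a
minimising $\hat g(t)$-geodesic from $p$ to each of its points. It follows that
$Z(R,t_1)$ is compact. By \eqref{mono} and the triangle inequality,
\begin{equation}\label{tube}
(x,t)\in Z(R-s,t_1)\ \Longrightarrow\
\hB{t'}_s(x)\times\{t'\}\subseteq Z(R,t_1)\ \text{ for all }t'\leq t .
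\end{equation}

Let $I(R,t_1)$ be the statement that $\Theta\leq\theta$ on $Z(R,t_1)$. In Steps 1--3
we find $\ga\in(0,1)$ and $L$, depending only on $n,c,\al$, such that
\begin{equation}\label{induct}
I(R,t_1)\ \Longrightarrow\ I(R-L\sqrt{t_1},t_2),\qquad t_2:=(1+\ga)t_1,
\end{equation}
whenever $R\leq1-\al/2$, $0<\sqrt{t_1}\leq\al/4$ and $t_2\leq T$. Step 4 iterates this.
So assume $I(R,t_1)$. Then $|\Riem|_g\leq8c/t$ on $Z(R,t_1)$.

\medskip\noindent
{\bf Step 1.} \emph{There is a $c_1=c_1(n,c)\geq8c$ such that the following holds for
$\ga=\ga(n,c,\al)$ small. Let $(x,t)\in Z(R-4\sqrt{t_1},t_2)$ with $t\geq t_1$, and
suppose that $d_{t'}(p,x)\leq1-\al/4$ for all $t'\in[t_1,t]$. Then}
\begin{equation}\label{bridge}
\Theta_0(x,t)\leq2\theta,\qquad|\Riem|_g(x,t)\leq c_1/t .
\end{equation}

Let $t'\in[t_1/2,t_1]$. By \eqref{tube}, $\Theta\leq\theta$ on
$\hB{t'}_{4\sqrt{t_1}}(x)$, and this ball has compact closure in $U$. Hence
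$$\hB{t'}_{\sqrt{t'}}(x)\subseteq\B{t'}_{2\sqrt{t_1}}(x)\subseteq\hB{t'}_{3\sqrt{t_1}}(x).$$
So the metric $g(t')/(4t_1)$ satisfies the hypotheses of Lemma \ref{small} at $x$, with
$\ell=\ell(n,c)$. Let $\de=\de(n,1)$ be the constant of Theorem \ref{pseudo}, and put
$s_1=2s_0(n,\ell,\de)\leq1$ and $r_1=s_1\sqrt{t_1}$. Then
$\mu(\B{t'}_{r_1}(x),g(t'),\tau)\geq-\de$ for $\tau\leq r_1^2$.

Let $\ga_0=\de s_1^2/2$ and require $\ga\leq\ga_0$. The interval $[(1-\ga_0)t_1,t]$
has length at most $\de r_1^2$. On this interval $g$ is $r_1$-complete at $x$. For
times up to $t_1$ this follows from the inclusions above. For later times $t'$ it
holds because $r_1\leq\al/4$, so that $\B{t'}_{r_1}(x)\subseteq\B{t'}_1(p)$. Theorem
\ref{pseudo}, started at time $(1-\ga_0)t_1$, gives
$$|\Riem|\leq\frac2{\ga_0t_1}\quad\text{on }\B{t'}_{r_1/4}(x),\qquad
(1-\ga_0/2)t_1\leq t'\leq t .$$
This proves the second inequality in \eqref{bridge}, with $c_1=\max(8c,4/\ga_0)$.
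Shi's estimates give $|\nabla\Riem|+|\hat\nabla\hRiem|\leq C(n,c)t_1^{-3/2}$ on
$\{x\}\times[t_1,t]$. Integrating the evolution equations of $g$, $\hat g$, $\Gamma$ and
$\hat\Gamma$ from $t_1$ to $t$, we get $\Theta_0(x,t)\leq\theta+C(n,c)\ga$. We fix $\ga$
so that this is at most $2\theta$.

\medskip\noindent
{\bf Step 2.} \emph{The distance assumption of Step 1 always holds.}

Let $Z'=Z(R-4\sqrt{t_1},t_2)\cap\{t\geq t_1\}$. We claim that $d_t(p,x)<1-\al/4$ on
$Z'$. If not, then by compactness and Lemma \ref{distance}(i) there is a point
$(x^*,t^*)\in Z'$ with $d_{t^*}(p,x^*)\geq1-\al/4$ and $t^*$ minimal.

We have $\Theta_0\leq2\theta$ at every $(x,t^*)\in Z'$. If $t^*=t_1$, this is part of
$I(R,t_1)$. If $t^*>t_1$, then $\{x\}\times[t_1,t^*]\subseteq Z'$, so
$d_t(p,x)\leq1-\al/4$ for $t<t^*$, and by continuity for $t=t^*$; thus Step 1 applies.
A minimising $\hat g(t^*)$-geodesic from $p$ to $x^*$ lies in this time slice of $Z'$.
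Measuring it with $g(t^*)$ gives
$d_{t^*}(p,x^*)\leq(1+2\theta)(1-\al/2)<1-\al/4$, a contradiction.

\medskip\noindent
{\bf Step 3.} \emph{We recover the constant $\theta$ on a smaller set.}

By $I(R,t_1)$ and Steps 1 and 2, the bounds \eqref{rough} hold on
$Z(R-4\sqrt{t_1},t_2)$ with $c_1$ in place of $c$. Let $L_0=L_0(n,c_1)$, and choose
$L>4$ with $(L-4)^2\geq2L_0^2\log(1/\theta)$. Let $(x,t)\in Z(R-L\sqrt{t_1},t_2)$ with
$t>0$, and let $s=(L-4)\sqrt{t_1}$. Then $s^2/t\geq L_0^2\log(1/\theta)\geq L_0^2$. By
\eqref{tube}, Lemma \ref{energy} applies at $x$ on $[0,t]$, and it gives
$\Theta(x,t)\leq\theta$. This proves \eqref{induct}.

\medskip\noindent
{\bf Step 4.} \emph{Iteration.}

Let $0<t\leq\min(T,K^{-2})$. Both solutions are smooth and they agree at time zero. So
$I(1-\al/2,(1+\ga)^{-j}t)$ holds for some large $j$, which we do not control. Apply
\eqref{induct} $j$ times. The total loss of radius is at most
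$$L\sqrt t\sum_{i\geq1}(1+\ga)^{-i/2}\leq\frac{L}{K(\sqrt{1+\ga}-1)},$$
whatever $j$ is. For $K=K(n,c,\al)$ large this is at most $\al/8$, and so
$I(1-\frac58\al,t)$ holds. We may also assume that $\be\sqrt c/K\leq\al/8$ and
$K\geq4L_0/\al$. If $x\in\hB{t}_{1-\al}(p)$, then $\rho(x,t)\leq1-\frac78\al$. By
\eqref{tube} and Lemma \ref{energy} with $s=\al/4$,
$$\Theta(x,t)\leq\exp\Big(-\frac{\al^2}{16L_0^2t}\Big)\leq\exp\Big(-\frac1{K^2t}\Big).$$
This proves Theorem \ref{compare}.\hfill$\Box$

\begin{remark}
The constants were fixed in the following order. First $\ell$, $s_1$, $\ga_0$, $c_1$
and $L_0$, which depend only on $n$ and $c$. Then $\ga$ and $L$, which also depend on
$\al$. Finally $K$. In particular $c_1$ does not depend on $\ga$, $L$ or $K$.
\end{remark}

\section{Proof of Theorem \ref{main}}
The comparison solution $\hat g$ comes from two known results.
\begin{itemize}
\item[(A)] (Theorem 1.1 of \cite{Lai}.) Let $B_s(p)\subseteq(M^n,g_0)$ have compact
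closure, where $s>4$. Suppose that $\curlR+\mathrm I\in\curlC$ on $B_s(p)$ and that
$\vol(B_1(x))\geq v>0$ for all $x\in B_{s-1}(p)$. Then there is a solution on
$B_{s-2}(p)\times[0,T_1]$ which starts from $g_0$ and satisfies $|\Riem|\leq C/t$ and
$\curlR+C\,\mathrm I\in\curlC$. Here $T_1>0$ and $C$ depend only on $n$ and $v$.
\item[(B)] (Lemma 2.3 of \cite{ST1}.) Let a solution be $s$-complete at $x$, with
$\Ricci\geq-k'$ and $|\Riem|\leq c/t$ on $\B{t}_s(x)$ for all $t$, and with
$\vol(\B0_s(x))\geq v>0$. Then $\vol(\B{t}_s(x))\geq\ep_0(n,v,k',s)>0$ for all
$t\leq T_2(n,v,k',s,c)$ at which the solution is defined, where $T_2>0$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
Scale so that $r=1$, and let $\la=\min(\al/100,k^{-1/2})$. All constants depend only on
$n,v_0,k,\al$, and `small $t$' means that $t$ is below such a constant.

We have $\Ricci(g(0))\geq-(n-1)k$ on $\B0_1(p)$. The Bishop--Gromov theorem bounds
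$\vol(\B0_\la(p))$ from below. It also shows that $\la$-balls whose centres lie in
$\B0_{1-4\la}(p)$, at distance at most $\la$ from each other, have comparable volumes.
Moving along a minimising geodesic from $p$, we get $\vol(\B0_\la(x))\geq v\la^n$ for all
$x\in\B0_{1-4\la}(p)$ and a constant $v>0$.

Apply (A) to $\la^{-2}g(0)$ with $s=\la^{-1}-4$, and scale back. We obtain, for small
$t$, a solution $\hat g$ on $\B0_{1-6\la}(p)$ with
$$\hat g(0)=g(0),\qquad|\hRiem|\leq c/t,\qquad\curlR(\hat g)+c\,\mathrm I\in\curlC .$$
Let $U=\B0_{1-10\la}(p)$. For $x\in U$ and small $t$, Lemma \ref{shrink} gives
$\hB{t}_\la(x)\subseteq\B0_{2\la}(x)$. So (B) gives
\begin{equation}\label{vol}
\vol_{\hat g(t)}(\hB{t}_\la(x))\geq\ep_0 .
\end{equation}
By the Bishop--Gromov theorem, $\hat g|_U$ satisfies the hypotheses of Theorem
\ref{compare} for small $t$, after increasing $c$. We apply that theorem with
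$r=1-10\la$ and with $\la$ in place of $\al$. After increasing $K$, we get
\begin{equation}\label{close}
|g-\hat g|+t|\Riem-\hRiem|\leq e^{-1/(K^2t)}\quad\text{on }W_t:=\hB{t}_{1-11\la}(p)
\end{equation}
for small $t$.

For small $t$, the set $W_t$ has compact closure in $U$ by Lemma \ref{shrink}, and
$|g-\hat g|\leq\la$ on it. A curve from $p$ which leaves $W_t$ therefore has
$g(t)$-length at least $1-12\la$. Hence $\B{t}_{1-\al}(p)\subseteq W_t$. The lower
Ricci bound gives $\hat g(t)\leq e^{2(n-1)ct}g(0)$, so also
$\B0_{1-\al}(p)\subseteq W_t$ for small $t$. Thus $G_t\subseteq W_t\subseteq\B0_1(p)$.

Now (c) follows from \eqref{close}. For (b), work at a point of $W_t$, and identify the
inner products $\hat g$ and $g$ by the positive $\hat g$-symmetric isometry between
them. This map differs from the identity by at most $C|g-\hat g|$. By \eqref{close}, the
two curvature operators then differ by at most $Ct^{-1}e^{-1/(K^2t)}$, which is at most
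one for small $t$. Since $\curlC$ is a convex cone containing the non-negative
operators, $\curlR(g)+(c+1)\mathrm I\in\curlC$.

For (d), note that $\hat g$ was built from the initial ball alone. So \eqref{close} also
holds with $g'$ in place of $g$, for the same $\hat g$, and (d) follows from the
triangle inequality when $N$ is large.

Finally, $\hB{t}_\la(p)\subseteq\B{t}_1(p)$ by \eqref{close}, so \eqref{vol} gives
$\vol(\B{t}_1(p))\geq2^{-n}\ep_0$. Running the argument once with $\al=\frac12$ gives
(a) with $\tilde v_0$ independent of $\al$. We choose $N$ so large that every
$t\leq N^{-2}$ is small in all the senses used above.
\end{proof}

\appendix
\section{Complete solutions with non-negative entropy}
The following rigidity statement is known: see \cite{WaB}, and Section 10 of
\cite{Per} for the argument. We include a short proof of the form used above.

\begin{lemma}\label{rigid}
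Let $(M^n,g(t))_{t\in(-b,0]}$ be a complete solution with bounded curvature, and suppose
that $\mu(M,g(t),-t)\geq0$ for all $t\in(-b,0)$. Then $g(0)$ is flat.
\end{lemma}
\begin{proof}
On $[-b/2,0]$ all derivatives of the curvature are bounded \cite{Shi}. Let $u$ be a
conjugate heat kernel based at time zero, let $\tau=-t$, and define $H$ and $P$ by
\eqref{Hdef}. Then $\int u=1$, and $H\leq0$ by Perelman's Harnack inequality (Corollary
9.3 of \cite{Per}, and \cite{CTY} in the non-compact case).

Apply \eqref{cut} with cut-off functions $\zeta$ which equal one on larger and larger
balls and have $|\nabla\zeta|\leq1$. The left hand side is non-negative. Also $m\to1$,
and the terms involving $\nabla\zeta$ and $\log\zeta$ tend to zero. Hence $H\equiv0$.
Now \eqref{Hevol}, with $V=\mathcal E=0$, gives $P\equiv0$.

So $\nabla^2f$ is bounded on compact time intervals, and $\nabla f$ has a global flow.
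The equation $P=0$ says that $\partial_t(g/\tau)=\mathcal L_{\nabla f}(g/\tau)$. Thus the
metrics $g(t)/\tau$ are all isometric, and $\tau\sup_M|\Riem(g(t))|$ is constant. It
tends to zero with $\tau$, because the curvature is bounded. So $g(t)$ is flat for
$-b/2<t<0$, and by continuity for $t=0$.
\end{proof}

\end{document}
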